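\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\fca}{\mathcal{F}}
\newcommand{\lca}{\mathcal{L}}
\newcommand{\cca}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

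\title{Every closed $G_2$-structure can be made almost ERP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We deform any closed $G_2$-structure on a compact $7$-manifold, within its cohomology class, into structures which after scaling have uniformly bounded geometry and are locally equivalent to the extremally Ricci pinched structure on the solvable Lie group $G_J$ on all but an arbitrarily small fraction of the volume. Bryant's integral pinching constant is therefore optimal on every such manifold. We also approximate every compact Laplacian flow by solutions which emerge from zero volume and have the steady soliton on $G_J$ as a blow-up limit. Every torsion-free $G_2$-structure on a compact manifold is, up to isotopy, the limit of a solution of this kind.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A {\it closed $G_2$-structure} on a $7$-manifold $M$ is a closed $3$-form $\vp$ which is linearly equivalent at each point to the form \eqref{flat} below. It induces a metric $g$, an orientation and a $4$-form $\psi:=\ast\vp$. The $2$-form $\tau:=-\ast d\psi$ is its {\it torsion}, and $\tau=0$ implies that $g$ is Ricci flat with holonomy in $G_2$. The {\it Laplacian flow} $\partial_t\vp=\Delta\vp=d\tau$ was introduced in \cite{B} as a way of looking for such torsion-free structures.

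Bryant proved in \cite[Corollary 3]{B} that if $M$ is compact and $\tau$ is not identically zero, then
\begin{equation}\label{pinch}
\fca(\vp):=\frac{\int_M\scal^2\vol}{\int_M|\Ric|^2\vol}\leq 3.
\end{equation}
The structures attaining the value $3$ are called {\it extremally Ricci pinched} (ERP). They solve the overdetermined equation
\begin{equation}\label{ERP}
d\tau=\tfrac16|\tau|^2\vp+\tfrac16\ast(\tau\wedge\tau),
\end{equation}
and they are very special. A compact ERP manifold has constant scalar curvature and carries complementary associative and coassociative foliations \cite{B}, its Laplacian flow is eternal \cite{FR}, and its automorphism group is finite \cite{K}. See \cite{CI,K} for further characterizations. Only five Lie groups admit a left-invariant ERP structure with completely solvable Lie algebra \cite{LN}. The unimodular one is $G_J=\RR^3\ltimes\RR^4$, where $\RR^3$ acts by the positive diagonal matrices of determinant one; its ERP structure $\phi_J$ was found in \cite{L}. Kath and Lauret \cite{KL} constructed lattices in $G_J$, which gave the first compact ERP manifolds not locally equivalent to Bryant's example, and Ball \cite{Bl} added a third compact example.

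All of this concerns equality in \eqref{pinch}. It leaves open how well the Ricci tensor can be pinched on a given manifold, such as a torus or a manifold with holonomy $G_2$. Since equality is so restrictive, one could expect a gap below $3$ on most manifolds, at least under bounds on the curvature and the injectivity radius. Our first result shows that there is never a gap, because the geometry of $G_J$ occurs in every deformation class. Manifolds are connected and without boundary, and $\phi_J$ is scaled so that $\scal=-3$.

\begin{theorem}\label{main}
Let $\vp$ be a closed $G_2$-structure on a compact $7$-manifold $M$. There are closed $G_2$-structures $\vp_k$, each joined to $\vp$ by a path of closed $G_2$-structures in the class $[\vp]$, and numbers $n_k\to\infty$, such that $\vol(M,\vp_k)\to0$ and the structures $\hat\vp_k:=n_k^3\vp_k$ have the following properties.
\begin{enumerate}[\rm (i)]
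\item The curvature, the torsion and each of their covariant derivatives are bounded, and the injectivity radius is bounded below, independently of $k$.
\item On a set containing at least the fraction $1-\frac1k$ of the volume of $(M,\hat\vp_k)$, the ball of radius $k$ about each point is equivalent to a ball in $(G_J,\phi_J)$.
\end{enumerate}
\end{theorem}

In particular, $(M,\hat\vp_k)$ converges to $(G_J,\phi_J)$ in the sense of Benjamini and Schramm (see \cite{AB}).

\begin{corollary}\label{sup}
On a compact $7$-manifold, the supremum of $\fca$ equals $3$ on every path component of the space of closed $G_2$-structures in a fixed cohomology class.
\end{corollary}

The structure $\phi_J$ is a steady soliton: its Laplacian flow $\phi_J(t)$ is defined for all $t\in\RR$ and evolves by diffeomorphisms. Our second result says that this soliton lies in the past of a small perturbation of any compact solution.

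\begin{theorem}\label{flow}
Let $\vp(t)$, $t\in[0,T]$, be a Laplacian flow of closed $G_2$-structures on a compact manifold $M$, and let $0<\ep<T$ and $m\in\mathbb N$. There are $t_-\in(-\ep,0)$ and a Laplacian flow $\tilde\vp(t)$, $t\in(t_-,T]$, in the same cohomology class, such that:
\begin{enumerate}[\rm (i)]
\item $\|\tilde\vp(t)-\vp(t)\|_{C^m}<\ep$ for all $t\in[\ep,T]$.
\item $\vol(M,\tilde\vp(t))\to0$ as $t\to t_-$.
\item There are $t_j\to t_-$ with $\fca(\tilde\vp(t_j))\to3$, scales $\lambda_j\to\infty$ and sets $E_j\subset M$, whose relative volume at time $t_j$ tends to $1$, such that for any $p_j\in E_j$ the pointed solutions
$$
\big(M,\ \lambda_j^3\,\tilde\vp(t_j+\lambda_j^{-2}t),\ p_j\big)
$$
converge smoothly to the eternal solution $(G_J,\phi_J(t))$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{holonomy}
Let $\bar\vp$ be a torsion-free $G_2$-structure on a compact manifold. There is a Laplacian flow on $(t_-,\infty)$ which satisfies {\rm (ii)} and {\rm (iii)} above and converges smoothly, as $t\to\infty$, to the pull-back of $\bar\vp$ by a diffeomorphism isotopic to the identity.
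\end{corollary}

Convergence to a torsion-free structure was known for initial data close to it in a $C^k$-norm \cite{LW2}, and more recently in the $C^0$-norm \cite{LiL}. The solutions in Corollary \ref{holonomy} exist on every compact manifold with holonomy $G_2$, and they pass through structures whose volume is an arbitrarily small fraction of the final one.

We point out two limitations. Corollary \ref{sup} is about integral pinching, and we do not know whether a pointwise bound $\scal^2\geq(3-\ep)|\Ric|^2$ restricts the topology. In Theorem \ref{flow}, the soliton is obtained along a sequence of times, and nothing is claimed about other blow-up limits.

In Section \ref{torus} we fold $\phi_J$ into a periodic $3$-form, which proves Theorem \ref{main} for the flat torus. We use the semi-flat ansatz of Baraglia \cite{Br}, in which $\phi_J$ corresponds to a product of three hyperbolas in $\RR^{3,3}$ (cf.\ \cite{Bl}); the hyperbolas are replaced by zigzags made of long hyperbolic arcs. Section \ref{general} transfers these forms to an arbitrary manifold through rapid oscillation, as in convex integration \cite{G}. Local modifications and coverings were used earlier by Mayther \cite{M}, who showed that the volume has infimum zero in every class. In Section \ref{lapflow} we prove that the Laplacian flow removes the oscillations in a short time, although their amplitude is large, and we obtain Theorem \ref{flow} by iterating backwards in time.

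\section{Explicit examples on the torus}\label{torus}

We use coordinates $(x,y)\in\RR^3\times\RR^4$ and the $2$-forms
$$
\alpha_1=dy^{12},\quad \alpha_2=dy^{13},\quad \alpha_3=-dy^{14},\qquad
\beta_1=dy^{34},\quad \beta_2=-dy^{24},\quad \beta_3=-dy^{23}.
$$
The flat $G_2$-structure is
\begin{equation}\label{flat}
\phi=dx^{123}+\sum_i dx^i\wedge(\alpha_i+\beta_i).
\end{equation}
Given smooth functions $\theta_i=\theta_i(x_i)$ of one variable and a constant $\kappa>0$, we set
$$
\omega_i=\kappa(e^{\theta_i}\alpha_i+e^{-\theta_i}\beta_i),\qquad
\overline\omega_i=\kappa(e^{\theta_i}\alpha_i-e^{-\theta_i}\beta_i),
$$
and
$$
\vp[\theta_1,\theta_2,\theta_3;\kappa]:=dx^{123}+\sum_i dx^i\wedge\omega_i.
$$

\begin{lemma}\label{formulas}
The form $\vp[\theta_1,\theta_2,\theta_3;\kappa]$ is a complete closed $G_2$-structure on $\RR^7$, with volume form $\kappa^2dx^{123}\wedge dy^{1234}$ and
\begin{gather*}
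\tau=\sum_i\theta_i'\,\overline\omega_i,\qquad
d\tau=\sum_i dx^i\wedge\big((\theta_i')^2\omega_i+\theta_i''\,\overline\omega_i\big),\\
\scal=-\sum_i(\theta_i')^2,\qquad |\Ric|^2=\sum_i\big((\theta_i')^4+(\theta_i'')^2\big).
\end{gather*}
\end{lemma}

\begin{proof}
The form is closed because $\omega_i$ depends only on $x_i$. It takes the shape \eqref{flat} in the coframe $dx^i$, $f^j:=\sqrt\kappa\,e^{h_j}dy^j$, where
\begin{align*}
2h_1&=\theta_1+\theta_2+\theta_3, & 2h_2&=\theta_1-\theta_2-\theta_3,\\
2h_3&=-\theta_1+\theta_2-\theta_3, & 2h_4&=-\theta_1-\theta_2+\theta_3.
\end{align*}
So the metric is a multiply warped product over Euclidean $\RR^3$, and it is complete. We have
$$
\psi=\kappa^2dy^{1234}+dx^{23}\wedge\omega_1+dx^{31}\wedge\omega_2+dx^{12}\wedge\omega_3,
\qquad d\psi=dx^{123}\wedge\sum_i\theta_i'\,\overline\omega_i.
$$
The $\overline\omega_i$ are anti-self-dual on the fibres, which gives $\tau$ and $d\tau$. Since $\sum h_j=0$, the Ricci tensor is diagonal in this coframe, with entries $-(\theta_i')^2$ on the base and $-\sum_i\partial_i^2h_j$ on the fibre.
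\end{proof}

\begin{example}\label{homog}
For $a\in\RR^3$, let $\phi_a:=\vp[a_1x_1,a_2x_2,a_3x_3;1]$. Here $df^j=dh_j\wedge f^j$ has constant coefficients, so $\phi_a$ is a left-invariant structure on a group $\RR^3\ltimes\RR^4$. These are the structures denoted by $(G_{a,b,c},\vp)$ in \cite{L,KL}. The group is $G_J$ if $a_1a_2a_3\neq0$, and
$$
\phi_J=\phi_{(1,1,1)}.
$$
It has $|\tau|^2=6$, $d\tau=\phi_J-dx^{123}$ and $\ast(\tau\wedge\tau)=-6\,dx^{123}$, so \eqref{ERP} holds. The two linear maps sending $(x,y)$ to
$$
(-x_1,-x_2,x_3,-y_1,y_2,y_3,-y_4)\quad\text{and}\quad (x_1,-x_3,x_2,y_1,y_2,y_4,-y_3)
$$
pull $\phi_a$ back to $\phi_{(-a_1,-a_2,a_3)}$ and $\phi_{(a_1,a_3,-a_2)}$. Hence all eight structures $\phi_a$ with $a\in\{\pm1\}^3$ are equivalent to $\phi_J$.

We recall the Laplacian flow of $\phi_a$ (cf.\ \cite{L}). The form
$$
dx^{123}+\sum_iA_i\,dx^i\wedge(e^{a_ix_i}\alpha_i+e^{-a_ix_i}\beta_i),\qquad A_i>0,
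$$
is equivalent by a diagonal linear map to $\phi_{a'}$, where $a_i'=a_i(A_1A_2A_3)^{1/3}/A_i$. By Lemma \ref{formulas}, it solves the flow if $\dot A_i=c_iA_i$, with $c_i:=(a_i')^2$. Then $\dot c_i=2c_i\big(\tfrac13\sum_l c_l-c_i\big)$, so $\max c_i$ does not increase. Thus for $a\in[-1,1]^3$ there is a solution $\phi_a(t)$, $t\geq0$, which at each time is equivalent to some $\phi_{a'}$ with $a'\in[-1,1]^3$. For $a=(1,1,1)$, the solution $\phi_J(t)$ is the pull-back of $\phi_J$ by $y\mapsto e^{t/2}y$.
\end{example}

We now fold $\phi_J$. Fix $\delta\in(0,1)$ and a smooth function $\rho:\RR\to[-1,1]$ with $\rho(r+\frac12)=-\rho(r)$, such that $|\rho|=1$ on finitely many intervals of total length greater than $1-\delta$ in $[0,1]$. Let $P$ be the primitive of $\rho$ satisfying $P(r+\frac12)=-P(r)$. For $L>0$ and $s\in[0,1]$ we define
$$
\theta(r):=L\,P(r/L),\qquad \kappa_s^{-1}:=\int_0^1e^{sLP(r)}dr=\int_0^1e^{-sLP(r)}dr,
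$$
and
$$
\Phi_s:=\vp[s\theta(x_1),s\theta(x_2),s\theta(x_3);\kappa_s].
$$
The functions $p_s^\pm(r):=\int_0^r(\kappa_se^{\pm s\theta}-1)$ are $L$-periodic, and
\begin{equation}\label{bs}
\Phi_s=\phi+db_s,\qquad b_s(x):=\sum_i\big(p_s^+(x_i)\alpha_i+p_s^-(x_i)\beta_i\big),\qquad b_0=0.
\end{equation}
So $\Phi_s$ is a path of cohomologous closed $G_2$-structures on the torus $\RR^7/L\ZZ^7$, starting at the flat one. Jensen's inequality gives $\kappa_s\leq1$.

\begin{definition}
A point $p$ of $(M,\vp)$ is {\it $\ep$-modelled} on $\phi_a$ if there is an embedding $F$ of the closed Euclidean ball of radius $1/\ep$ in $\RR^7$, with $F(0)=p$, such that $F^*\vp-\phi_a$ has $C^{\lfloor1/\ep\rfloor}$-norm less than $\ep$. A sequence $(M_k,\vp_k,p_k)$ {\it converges} to $(N,\chi,o)$ if there are embeddings $F_k$ into $M_k$ of open sets exhausting $N$, such that $F_k^{-1}(p_k)\to o$ and $F_k^*\vp_k\to\chi$ smoothly on compact sets.
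\end{definition}

If $o$ is $\ep$-modelled on $\phi_a$, then so is $p_k$ for large $k$.

\begin{lemma}\label{folded}
For each $\ep>0$, one can choose $\rho$ and $L$ so that:
\begin{enumerate}[\rm (i)]
\item For all $s$, every point of $(\RR^7,\Phi_s)$ is $\ep$-modelled on some $\phi_a$ with $a\in[-1,1]^3$.
\item There is a periodic open set of Lebesgue density greater than $1-\ep$, about each point of which the $\Phi_1$-ball of radius $1/\ep$ is equivalent to a ball in $(G_J,\phi_J)$.
\item $\kappa_1^2<\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\rho$ as above with $(1-\delta)^3>1-\ep$. Given a point $(x^0,y^0)$, we translate it to the origin and rescale each $y_j$ by a constant. This changes $\Phi_s$ into $\vp[\tilde\theta_1,\tilde\theta_2,\tilde\theta_3;1]$, where
$$
\tilde\theta_i(r)=s\big(\theta(x_i^0+r)-\theta(x_i^0)\big).
$$
As $L\to\infty$, the difference between $\tilde\theta_i(r)$ and $s\rho(x_i^0/L)\,r$ is $O(1/L)$ with all derivatives on compact sets, uniformly in $s$ and $x^0$. This proves (i).

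For large $L$, the numbers $r^0$ such that $\theta$ is affine of slope $\pm1$ near $[r^0-1/\ep,r^0+1/\ep]$ form a periodic open set of density greater than $1-\delta$. Suppose that $s=1$ and that all three $x^0_i$ lie in this set. Then the transformed form equals some $\phi_a$, $a\in\{\pm1\}^3$, on the slab $\max|x_i|<1/\ep$. The slab contains the ball of radius $1/\ep$ because $g\geq\sum dx_i^2$, so (ii) follows from Example \ref{homog}. Finally, $\kappa_1\to0$ as $L\to\infty$, since $P$ is positive somewhere.
\end{proof}

\section{Oscillation on an arbitrary manifold}\label{general}

Let $\vp$ be a closed $G_2$-structure on a compact manifold $M$. We first make it flat on most of $M$.

\begin{lemma}\label{flatten}
For each $\eta>0$ there are a closed $G_2$-structure $\vp'\in[\vp]$ with $\|\vp'-\vp\|_{C^0}<\eta$, and a finite disjoint union $U$ of open coordinate balls, such that $\vp'=\phi$ in the coordinates of each ball and $\vol(M\setminus U,\vp')<\eta$.
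\end{lemma}

\begin{proof}
At any point, take normal coordinates for a frame in which $\vp$ equals $\phi$. The Poincar\'e lemma gives $\vp-\phi=d\gamma$ on the ball $B_r$, with $|\gamma|\leq Cr^2$ and $|d\gamma|\leq Cr$, where $C$ does not depend on the point. For $\mu<1$, let $f$ be a cut-off function supported in $B_r$ and equal to $1$ on $B_{\mu r}$, with $|df|\leq2/((1-\mu)r)$. Then $\vp-d(f\gamma)$ equals $\phi$ on $B_{\mu r}$ and differs from $\vp$ by $O(r/(1-\mu))$. Choose $\mu$ close to $1$, and then a small upper bound for $r$. By Vitali's covering theorem, finitely many disjoint balls of this size cover all but an arbitrarily small part of the volume. We modify $\vp$ in each of them.
\end{proof}

For small $\eta$, the segment from $\vp$ to $\vp'$ consists of closed $G_2$-structures. We write $z=(x,y)$ for the coordinates on each ball of $U$. Fix $\rho$, $L$ and a smooth function $\sigma:M\to[0,1]$ with compact support in $U$, and define
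\begin{equation}\label{phin}
\vp^{(n)}:=\vp'+d\Big(\tfrac1n\,b_{\sigma(z)}(nx)\Big),\qquad n\in\mathbb N.
\end{equation}
Here and below, an argument $nx$ means that the coefficients of the form are evaluated at $nx$; the form is not pulled back. Since $b_0=0$, we have $\vp^{(n)}=\vp'$ outside $\supp\sigma$.

\begin{lemma}\label{twoscale}
For large $n$, the form $\vp^{(n)}$ is a closed $G_2$-structure, joined to $\vp'$ by a path of closed $G_2$-structures in $[\vp]$. If $p_n\to p$ in $M$, then a subsequence of $(M,n^3\vp^{(n)},p_n)$ converges to $(\RR^7,\Phi_{\sigma(p)},o)$ for some $o$.
\end{lemma}

\begin{proof}
By \eqref{bs}, on $U$ we have
\begin{equation}\label{expand}
\vp^{(n)}=\Phi_{\sigma(z)}(nx)+\tfrac1n\,d\sigma\wedge(\partial_sb_s)|_{s=\sigma(z)}(nx).
\end{equation}
The values of the forms $\Phi_s$ fill a compact set of positive $3$-forms, and the second term is $O(1/n)$. So $\vp^{(n)}$ is positive for large $n$. The same holds with $r\sigma$ in place of $\sigma$, uniformly in $r\in[0,1]$, and this gives the path.

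If $p\in U$, choose $z_n\in\frac Ln\ZZ^7$ with $n(p_n-z_n)$ bounded, and use the coordinates $Z=n(z-z_n)$. The coefficients of $n^3\vp^{(n)}$ in these coordinates are those of \eqref{expand}, with $\sigma$ evaluated at $z_n+Z/n$ and $nx$ replaced by the first three components of $Z$. They converge smoothly on compact sets to the coefficients of $\Phi_{\sigma(p)}$. If $p\notin U$, then $\vp^{(n)}=\vp'$ near $p$, and the limit is $\phi=\Phi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $k$, set $\ep=1/(3k)$ and make the following choices in order.
\begin{enumerate}[(1)]
\item Take $\rho$ and $L$ as in Lemma \ref{folded}.
\item Take $\vp'$, $U$ and $\sigma$ so that $\|\vp'-\vp\|_{C^0}<\ep$ and the interior $W$ of $\{\sigma=1\}$ satisfies
$$
\vol(M\setminus W,\vp')<\ep\,\kappa_1^2\vol(W,\vp').
$$
This is possible by Lemma \ref{flatten}.
\item Take $n_k\geq k$ sufficiently large, and set $\vp_k:=\vp^{(n_k)}$.
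\end{enumerate}
By Lemmas \ref{folded} and \ref{twoscale}, for large $n$ every point of $(M,n^3\vp^{(n)})$ is $\ep$-modelled on some $\phi_a$, $a\in[-1,1]^3$. Indeed, a sequence of points where this fails would have a limit where it holds. We conclude that
\begin{equation}\label{limits}
\begin{minipage}{0.8\textwidth}
along any subsequence and for any points $p_k$, a further subsequence of $(M,\hat\vp_k,p_k)$ converges to some $(\RR^7,\phi_a,0)$ with $a\in[-1,1]^3$.
\end{minipage}
\end{equation}
This implies (i).

By \eqref{expand} and Lemma \ref{formulas},
$$
\lim_{n\to\infty}\vol(M,\vp^{(n)})=\int_M\kappa_\sigma^2\vol_{\vp'}<(1+\ep)\kappa_1^2\vol(W,\vp').
$$
Since $\kappa_1^2<\ep$, we get $\vol(M,\vp_k)\to0$. On $W$, the structure $n^3\vp^{(n)}$ is exactly $\Phi_1$ in the coordinates $nz$. The metric of $\Phi_1$ is uniformly equivalent to the Euclidean one. So for large $n$, its balls of radius $1/\ep$ centred in a given compact subset of $W$ lie in $W$, and they are also balls of $(M,n^3\vp^{(n)})$. By Lemma \ref{folded} (ii), for large $n$ the points with the property in (ii) fill a $\vp^{(n)}$-volume greater than $(1-\ep)\kappa_1^2\vol(W,\vp')$. Their relative volume is thus at least $(1-\ep)/(1+\ep)>1-\frac1k$.
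\end{proof}

\begin{proof}[Proof of Corollary \ref{sup}]
The functional $\fca$ is scale invariant, and $\phi_J$ has $\scal^2=9$ and $|\Ric|^2=3$. By Theorem \ref{main}, the mean values of $\scal^2$ and $|\Ric|^2$ on $(M,\hat\vp_k)$ tend to $9$ and $3$. So $\fca(\vp_k)\to3$, and \eqref{pinch} gives the opposite inequality.
\end{proof}

\begin{remark}
In the same way, the mean value of any continuous local invariant of $\hat\vp_k$ tends to its value on $\phi_J$. For instance, the difference between the two sides of \eqref{ERP} tends to zero with all its derivatives, in the normalized $L^p$-norm for every $p<\infty$.
\end{remark}

\section{The Laplacian flow}\label{lapflow}

We use the following identities for a closed $G_2$-structure and a vector $V$ (see \cite{B}):
\begin{equation}\label{ids}
\tau\wedge\psi=0,\qquad d\psi=-\ast\tau,\qquad \ast(\iota_V\vp)=V^\flat\wedge\psi=\tfrac12\,\iota_V\vp\wedge\vp.
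\end{equation}
Along the flow (see \cite{B,LW1}),
\begin{equation}\label{evol}
\partial_tg(V,V)=-2\Ric(V,V)-\tfrac13|\tau|^2|V|^2+|\iota_V\tau|^2,\qquad \partial_t\vol=\tfrac13|\tau|^2\vol.
\end{equation}
If $\vp(t)$ is a solution, then so is $\lambda^3\vp(\lambda^{-2}t)$. Set $\Lambda:=\sup(|\Rm|^2+|\nabla\tau|^2)^{1/2}$. We quote three facts about the flow on a compact manifold.
\begin{enumerate}[(a)]
\item There is a unique short-time solution \cite{BX}, and it extends as long as $\Lambda$ stays bounded \cite{LW1}.
\item If $\Lambda\leq K$ on $[0,T]$, then each covariant derivative of $\Rm$ and $\tau$ is bounded on $[0,T]$ in terms of $K$, $T$ and bounds for the derivatives at $t=0$ \cite[proof of Lemma 3.1]{LW2}.
\item A torsion-free $\bar\vp$ has a $C^\infty$-neighbourhood in $[\bar\vp]$ in which all solutions exist for all positive time and converge smoothly to pull-backs of $\bar\vp$ by diffeomorphisms isotopic to the identity \cite[Theorem 1.3]{LW2}.
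\end{enumerate}
Sections \ref{lim-sec}--\ref{c0-sec} collect auxiliary results, and Theorem \ref{flow} is proved in Section \ref{proof-sec}.

\subsection{Limits of solutions}\label{lim-sec}
We call a solution on $[0,T]$ {\it bounded} if it is complete and $\Rm$, $\tau$ and each of their covariant derivatives are bounded. The next lemma is the energy argument of Kotschwar \cite{Ko}, which was adapted to the compact Laplacian flow in \cite[Section 6]{LW1}.

\begin{lemma}\label{unique}
Two bounded solutions with the same initial value coincide.
\end{lemma}

\begin{proof}
For any solution, $S:=(\tau,\nabla\tau,\Rm)$ satisfies an equation $(\partial_t-\tr\nabla^2)S=R$, where $R$ is a polynomial in $g^{\pm1}$, $\vp$, $\psi$, $S$ and $\nabla S$ \cite[Section 3]{LW1}. Moreover, $\partial_t\vp$ is algebraic in $\vp$ and $S$, and $\partial_t\nabla$ is algebraic in $\vp$, $S$ and $\nabla S$. For two bounded solutions, set $Y:=(\vp-\tilde\vp,\nabla-\tilde\nabla)$ and $D:=S-\tilde S$. These tensors are bounded, and subtracting the equations gives
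$$
|\partial_tY|+|(\partial_t-\tr\nabla^2)D-\operatorname{div}A|\leq C(|Y|+|D|+|\nabla D|),\qquad |A|\leq C|Y|,
$$
where $A$ arises from the difference of the two Laplacians applied to $\tilde S$. Let $r$ be the initial distance to a point. Volumes of balls grow at most exponentially, so for large $K$ the energy $\mathcal E:=\int(|Y|^2+|D|^2)e^{-Kr}\vol$ is finite. Integrating by parts and absorbing the terms with $\nabla D$, we obtain $\mathcal E'\leq C\mathcal E$. Since $\mathcal E(0)=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{limit}
Let $\cca$ be a family of bounded solutions on $[0,T]$, with uniform bounds. Let $\vp_k$ be closed $G_2$-structures on a compact manifold $M$. Suppose that along any subsequence and for any points $p_k$, a further subsequence of $(M,\vp_k,p_k)$ converges to the initial value of a member of $\cca$. Then for large $k$ the solutions $\vp_k(t)$ exist on $[0,T]$, with uniform bounds. If $\chi\in\cca$ and $F_k^*\vp_k\to\chi(0)$ as in the definition of convergence, then $F_k^*\vp_k(t)\to\chi(t)$ smoothly on compact sets of space-time.
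\end{lemma}

\begin{proof}
Let $K$ bound $\Lambda$ on $\cca$. The hypothesis gives uniform bounds for each derivative of $\Rm$ and $\tau$ at $t=0$, and $\Lambda<K+1$ at $t=0$ for large $k$. Let $[0,T_k]\subset[0,T]$ be the largest interval on which $\vp_k(t)$ exists and has $\Lambda\leq K+1$; it is closed by (a). By (b), all derivatives are uniformly bounded on $[0,T_k]$. If $F_k^*\vp_k\to\chi(0)$, the Arzel\`a--Ascoli theorem shows that a subsequence of $F_k^*\vp_k(t)$ converges to a bounded solution on $[0,\lim T_k]$. This solution is $\chi(t)$, by Lemma \ref{unique}. If $T_k<T$ along a subsequence, we choose $p_k$ where the value $K+1$ is attained at time $T_k$, and contradict the bound $\Lambda\leq K$ for $\chi$.
\end{proof}

\subsection{Evolution on the torus}\label{torus-flow}
We next show that the flow flattens the folded structures. Related flows with torus symmetry were studied in \cite{HWY,LL}. Our argument combines a maximum principle for the lengths of Killing fields with the oscillation argument of Evans and Krylov. Fix $\rho$ and $L$, and let $\Phi_s(t)$ be the lift to $\RR^7$ of the solution on $\RR^7/L\ZZ^7$ starting at $\Phi_s$.

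\begin{proposition}\label{relax}
The solutions $\Phi_s(t)$ exist for all $t\geq0$ and depend continuously on $s$. Given $\delta>0$, for every sufficiently large $T$ there is a smooth family of $L$-periodic maps $\zeta_s:\RR^3\to\RR^3$, with $\zeta_0=0$, such that $F_s(x,y):=(x+\zeta_s(x),y)$ is a diffeomorphism and
$$
|\Phi_s(T)-F_s^*\phi|<\delta\qquad\text{for all }s\in[0,1],
$$
the norm being that of $F_s^*\phi$.
\end{proposition}

\begin{proof}
We write $\vp=\Phi_s(t)$. All constants below are independent of $s$.

\smallskip\noindent{\it Step 1: the reduced equations.}
By uniqueness, $\vp$ is invariant under translations in $y$ and under $y\mapsto-y$. The eigenspaces of an involution in $G_2$ are an associative $3$-plane and its orthogonal complement. Hence $g=g_B+G$, where $g_B$ is a metric on $\RR^3$ and $G=G(x,t)$ is an inner product on $\RR^4$, and
$$
\vp=e^{123}+\sum_ie^i\wedge\omega_i.
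$$
Here $e^i$ is an oriented $g_B$-orthonormal coframe, and the $\omega_i$ are equal to $\alpha_i+\beta_i$ in a suitable $G$-orthonormal coframe. The orientations of both factors are the standard ones, by continuity. Let $\tau_F$ be the component of $\tau$ in $\Lambda^2(\RR^4)^*$, and define
$$
u:=\sum_ix_i(\alpha_i+\beta_i)+b_s+\int_0^t\tau_F\,dt,\qquad u(\cdot,t):\RR^3\to\Lambda^2(\RR^4)^*.
$$
Then $\vp=e^{123}+du$, so $\omega_i=e_i(u)$. Set $w:=\frac12\log\det G$ and $q_i:=e_i(w)$. On functions of $x$, the operator $\lca:=\operatorname{div}\operatorname{grad}$ of $g$ equals $\lca_B+\la dw,d\,\cdot\ra$, where $\lca_B$ is that of $g_B$. We put $\Box:=\partial_t-\lca$.

From $\psi=e^wdy^{1234}+\ast_Bdu$ we obtain $\tau=-\ast_Bdw-\ast_G\lca_Bu$. The identity $\tau\wedge\psi=0$ says that the self-dual part of $\tau_F$ is $\frac12\sum q_i\omega_i$. Therefore
\begin{equation}\label{tau}
\tau=-\ast_Bdw+\tfrac12\sum_iq_i\omega_i+\tau^-,\qquad |\tau|^2=\tfrac32|q|^2+|\tau^-|^2,
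\end{equation}
with $\tau^-$ anti-self-dual on the fibre. Moreover, $\tau_F=\lca_Bu+\sum q_i\omega_i=\lca u$, that is,
\begin{equation}\label{caloric}
\Box u=0.
\end{equation}
The base component of the flow equation is $\partial_te^{123}=-(\lca_Bw)e^{123}$. Together with \eqref{evol}, this gives $\partial_tw=\lca_Bw+\frac13|\tau|^2$, and so
\begin{equation}\label{w}
\Box w=\tfrac13|\tau^-|^2-\tfrac12|q|^2,\qquad \Box e^{-w/2}=-\tfrac16e^{-w/2}|\tau^-|^2\leq0.
\end{equation}

\smallskip\noindent{\it Step 2: the fibre metric stays in a compact set.}
Let $V\neq0$ be a constant vector field along $\RR^4$, and $N:=G(V,V)$. Since $V$ is Killing, Bochner's formula and \eqref{evol} give
\begin{equation}\label{N}
\Box N=-|dV^\flat|^2+|\iota_V\tau|^2-\tfrac13|\tau|^2N.
\end{equation}
Also $d(\iota_V\vp)=0$, so \eqref{ids} implies $dV^\flat\wedge\psi=-V^\flat\wedge\ast\tau$. Wedging with $Y^\flat$ yields
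\begin{equation}\label{killing}
\la dV^\flat,\iota_Y\vp\ra=\tau(V,Y)\qquad\text{for all }Y.
\end{equation}
We compute at a point, scaling $V$ so that $N=1$ there. Define $Y_i$ by $Y_i^\flat=\iota_V\omega_i$; then $V,Y_1,Y_2,Y_3$ is an orthonormal basis of $\RR^4$. Set
$$
H_i:=\tau^-(V,Y_i),\qquad \nu_i:=e_i(\log N).
$$
Then $|\tau^-|^2=2|H|^2$, $\tau(V,Y_i)=\frac12q_i+H_i$ and $|\iota_V\tau|^2=|\frac12q+H|^2$. We can write
$$
dV^\flat=\sum_i\nu_i\,e^i\wedge V^\flat+\gamma,\qquad \iota_{Y_i}\vp=e^i\wedge V^\flat+\gamma_i,
$$
where $\gamma$ and $\gamma_i$ lie in the span of the forms $e^j\wedge Y_l^\flat$. The $\gamma_i$ are mutually orthogonal and $|\gamma_i|^2=2$. By \eqref{killing}, $\la\gamma,\gamma_i\ra=\frac12q_i+H_i-\nu_i$, and hence
$$
|dV^\flat|^2\geq|\nu|^2+\tfrac12\big|\tfrac12q+H-\nu\big|^2.
$$
Substituting in \eqref{N} and using \eqref{tau},
$$
\Box\log N\leq-\tfrac12\big|\tfrac12q+H-\nu\big|^2+\big|\tfrac12q+H\big|^2-\tfrac12|q|^2-\tfrac23|H|^2.
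$$
Now let $\ell:=\log N+\frac18w$, so that $\nu=d\ell-\frac18q$. With \eqref{w} we obtain
$$
\Box\ell\leq-\tfrac{65}{128}|q|^2+\tfrac38\la q,H\ra-\tfrac1{12}|H|^2+\big\la\tfrac58q+H,d\ell\big\ra-\tfrac12|d\ell|^2.
$$
The quadratic form in $(q,H)$ is negative definite, because
$$
\big(\tfrac38\big)^2=\tfrac{54}{384}<\tfrac{65}{384}=4\cdot\tfrac{65}{128}\cdot\tfrac1{12}.
$$
Thus $\Box\ell\leq C_0|d\ell|^2$ for a universal constant $C_0>0$, and so $\Box e^{C_0\ell}\leq0$. In terms of $\tilde G:=e^{w/8}G$, which has $\det\tilde G=e^{5w/2}$, we have shown that
\begin{equation}\label{subsol}
\tilde G(V,V)^{C_0}\quad\text{and}\quad(\det\tilde G)^{-1/5}\quad\text{are subsolutions of }\Box.
\end{equation}
By the maximum principle, $\tilde G$ is bounded above and its determinant is bounded below. So $\tilde G$ and $G$ stay in fixed compact sets of positive definite matrices.

\smallskip\noindent{\it Step 3: coordinates.}
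Let $\pi:\Lambda^2(\RR^4)^*\to\RR^3$ send $\alpha_i+\beta_i$ to the $i$-th basis vector and $\alpha_i-\beta_i$ to zero, and set $\xi:=\pi\circ u$. The wedge product is positive definite on the image of $du$ and negative definite on $\ker\pi$. Hence $\xi(\cdot,t)$ is a local diffeomorphism, and it is a diffeomorphism because $\xi-x$ is periodic.

In the coordinates $(\xi,y)$ we have $\vp=\Psi(G)$, for a fixed smooth function $\Psi$ of the matrix $G$. Indeed, $du$ is the inverse of $\pi$ restricted to the $G$-self-dual forms, $g_B$ is determined by $|du(X)|_G^2=2g_B(X,X)$, and $e^{123}$ is its volume form. By \eqref{caloric}, in the coordinates $(\xi,t)$ the operator $\Box$ has no first order spatial terms:
$$
\Box=\partial_t-a^{ij}(G)\,\partial_i\partial_j,\qquad a^{ij}:=\la d\xi^i,d\xi^j\ra.
$$
It is uniformly parabolic by Step 2. Since $dV^\flat$ and $\tau$ are linear in $\partial G$, equation \eqref{N} becomes a system
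\begin{equation}\label{system}
\partial_tG-a^{ij}(G)\,\partial_i\partial_jG=Q_G(\partial G,\partial G),
\end{equation}
where $Q_G$ is quadratic and depends smoothly on $G$.

\smallskip\noindent{\it Step 4: decay of the oscillation.}
Choose a sufficiently fine finite net $V_1,\dots,V_m$ in the unit sphere of $\RR^4$. Let $v_0:=(\det\tilde G)^{-1/5}$ and $v_l:=\tilde G(V_l,V_l)^{C_0}$ for $l\geq1$. We claim that for any two values $G,G'$ in the compact set of Step 2,
\begin{equation}\label{separate}
|G-G'|\leq C\max_{0\leq l\leq m}\big(v_l(G)-v_l(G')\big).
\end{equation}
To see this, let $D:=\tilde G-\tilde G'$, with operator norm $|D|$, and fix a small $\eta>0$. If $D$ has an eigenvalue at least $\eta|D|$, then $D(V_l,V_l)\geq\frac12\eta|D|$ for some $l\geq1$. If not, $-|D|$ is an eigenvalue, and
$$
\log\det\tilde G-\log\det\tilde G'\leq\tr\big((\tilde G')^{-1}D\big)\leq-c|D|,
$$
so that $l=0$ works.

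Consider the cylinders $Q_r:=B_r(\xi_0)\times(t-r^2,t]$, $r\leq\sqrt t$, and let $M_l(r):=\sup_{Q_r}v_l$. The Krylov--Safonov weak Harnack inequality \cite[Chapter VII]{Lb} gives $p>0$ and a subcylinder $Q_r'\subset Q_r$ of fixed shape such that the $L^p$-mean over $Q_r'$ of any nonnegative supersolution on $Q_r$ is at most $C$ times its infimum on $Q_{r/4}$. By \eqref{subsol}, this applies to each $M_l(r)-v_l$. Hence there is one point of $Q_r'$ at which
$$
M_l(r)-v_l\leq C\sum_j\big(M_j(r)-M_j(r/4)\big)\qquad\text{for all }l.
$$
Let $G'$ be the value of $G$ at that point. By \eqref{separate}, the same sum bounds $\osc_{Q_r}G$, up to a constant. Therefore $\Omega(r):=\sum_l\osc_{Q_r}v_l$ satisfies $\Omega(r)\leq C(\Omega(r)-\Omega(r/4))$. Iterating, we find $\alpha\in(0,1)$ with
\begin{equation}\label{holder}
\osc_{Q_r}G\leq C\,(r/\sqrt t\,)^\alpha,\qquad 0<r\leq\sqrt t.
\end{equation}

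\smallskip\noindent{\it Step 5: conclusion.}
Suppose that the maximal existence time is finite. If $|\partial G|$ is unbounded, rescale parabolically at points where it attains new maxima tending to infinity. We get solutions of \eqref{system} on $Q_1$ with $|\partial G|\leq1$ and equality at the top centre. By \eqref{holder}, their parabolic H\"older seminorms tend to zero. The interior $W^{2,p}$-estimate bounds $\partial G$ in a H\"older norm, so $\partial G\to0$ at the top centre by interpolation. This is a contradiction, so $\partial G$ is bounded. The $W^{2,p}$ and Schauder estimates then bound all derivatives of $G$, and hence $\Lambda$. This contradicts (a). So the solutions exist for all time, and they depend continuously on $s$ by Lemma \ref{limit}.

By \eqref{holder}, the oscillation of $\Psi(G)$ over a period is $O(t^{-\alpha/2})$. Its mean value is $\phi$, because the flow and the change of coordinates preserve the cohomology class on the torus. Hence $|\Psi(G)-\phi|=O(t^{-\alpha/2})$, and we take $\zeta_s:=\xi(\cdot,T)-x$. This family is continuous in $s$ for the $C^\infty$-topology and vanishes for $s=0$. A small perturbation makes it smooth in $s$.
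\end{proof}

\subsection{Uniformly close initial data}\label{c0-sec}
The following lemma uses the method of Koch and Lamm \cite{KoL}. For a torsion-free background it is essentially \cite[Theorem 1.1]{LiL}.

\begin{lemma}\label{C0}
Let $\vp(t)$, $t\in[0,T]$, be a solution on a compact manifold $M$, and let $\chi_k$ be closed $G_2$-structures converging to $\vp(0)$ in $C^0$. For large $k$ there are diffeomorphisms $f_k$ isotopic to the identity such that the solutions starting at $f_k^*\chi_k$ exist on $[0,T]$ and converge to $\vp(t)$ smoothly on compact subsets of $M\times(0,T]$.
\end{lemma}

\begin{proof}
Fix a background Levi-Civita connection $\nabla$. Bryant and Xu \cite{BX} define a vector field $X(\chi)$, linear in $\nabla\chi$, such that the modified flow
$$
\partial_t\chi=d(\tau_\chi+\iota_{X(\chi)}\chi)
$$
has short-time solutions, and its linearization along closed forms is $\upsilon\mapsto-\Delta_\chi\upsilon+d(E\upsilon)$, with $E$ of order zero. The $2$-form in brackets is a smooth function of $\chi$ and $\nabla\chi$, linear in $\nabla\chi$. Let $\bar\chi(t)$, $t\in[0,t_0]$, and $\chi_k(t)$ be the modified solutions starting at $\vp(0)$ and $\chi_k$. As long as $\upsilon:=\chi_k(t)-\bar\chi(t)$ is small, it satisfies
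$$
\partial_t\upsilon+\Delta_{\bar\chi(t)}\upsilon=dR,\qquad R=R_1(\upsilon)+R_2(\upsilon,\nabla\upsilon),
$$
where $R_1$ is linear and $R_2$ is bilinear, with coefficients depending smoothly on the point, the time and $\upsilon$.

Let $\|\upsilon\|_1$ be the supremum over $t$ of the parabolic $C^{1,\alpha}$-norm of $\upsilon$ on $M\times[t/2,t]$, with derivatives measured at the scale $\sqrt t$. Let $\|R\|_0$ be the supremum of $\sqrt t$ times the corresponding $C^{0,\alpha}$-norm. The gradient of the heat kernel from time $t'$ to time $t$ has $L^1$-norm $O((t-t')^{-1/2})$, and $\int_0^t((t-t')t')^{-1/2}dt'=\pi$. Duhamel's formula and the interior Schauder estimate in divergence form therefore give
$$
\|\upsilon\|_1\leq C\big(\|\upsilon(0)\|_{C^0}+\|R\|_0\big).
$$
On the other hand, $\|R\|_0\leq C(\sqrt{t_0}\,\|\upsilon\|_1+\|\upsilon\|_1^2)$ while $\|\upsilon\|_1$ is small. If $t_0$ is small and $k$ is large, a continuity argument in the length of the time interval gives $\|\upsilon\|_1\leq C\|\upsilon(0)\|_{C^0}$. The second order part of $dR$ has small coefficients, so Schauder estimates bound all higher derivatives away from $t=0$. Thus $\chi_k(t)$ exists on $[0,t_0]$ and converges smoothly to $\bar\chi(t)$ on compact subsets of $M\times(0,t_0]$.

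Let $f(t)$ be the isotopy generated by $-X(\bar\chi(t))$, with $f(0)$ the identity, so that $\vp(t)=f(t)^*\bar\chi(t)$. Let $f_k(t)$ be generated by $-X(\chi_k(t))$ and normalized by $f_k(t_0)=f(t_0)$. Then $f_k(t)^*\chi_k(t)$ is a Laplacian flow, and it converges to $\vp(t)$ on compact subsets of $M\times(0,t_0]$. Lemma \ref{limit} extends existence and convergence to $[t_0,T]$. We take $f_k:=f_k(0)$.
\end{proof}

\subsection{Solutions emerging from zero volume}\label{proof-sec}
We now follow the structures of Theorem \ref{main} along the flow.

\begin{proposition}\label{homogenize}
The sequence in Theorem \ref{main} can be chosen with the following additional properties.
\begin{enumerate}[\rm (i)]
\item There are times $s_k\to0$, with $n_k^2s_k\to\infty$, and diffeomorphisms $h_k$ isotopic to the identity, such that $\vp_k(t)$ exists on $[0,s_k]$ and $h_k^*\vp_k(s_k)\to\vp$ in $C^0$.
\item For every $T$, the solutions $\hat\vp_k(t)$ have uniform bounds on $[0,T]$ for large $k$. Based at any points as in Theorem \ref{main} {\rm (ii)}, they converge to $\phi_J(t)$ on $[0,T]$.
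\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from \eqref{limits} and Lemma \ref{limit}, with $\cca$ the family of solutions $\phi_a(t)$ in Example \ref{homog}.

For (i), fix $k$ and make the choices (1) and (2) in the proof of Theorem \ref{main}. Take $T\geq k$ and $\zeta_s$ as in Proposition \ref{relax}, with $\delta=1/k$. We apply Lemma \ref{limit} to the sequence $n^3\vp^{(n)}$, using the family $\cca=\{\Phi_s(t):s\in[0,1]\}$ and the charts of Lemma \ref{twoscale}. It shows that $\vp^{(n)}(t)$ exists on $[0,T/n^2]$ for large $n$. Testing along convergent sequences of points, it also shows that, uniformly as $n\to\infty$,
$$
\vp^{(n)}(T/n^2)=
\begin{cases}
\Phi_{\sigma(z)}(T)(nx)+o(1)&\text{on }\supp\sigma,\\
\vp'+o(1)&\text{elsewhere.}
\end{cases}
$$
Define $F^{(n)}:M\to M$ to be the identity outside $\supp\sigma$ and
$$
F^{(n)}(z):=z+\tfrac1n\big(\zeta_{\sigma(z)}(nx),0\big)\qquad\text{on }U.
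$$
For large $n$ this is well defined, and its differential at $z\in U$ is $dF_{\sigma(z)}(nx)+O(1/n)$. So $F^{(n)}$ is a local diffeomorphism. Replacing $\sigma$ by $r\sigma$, $r\in[0,1]$, gives a homotopy of local diffeomorphisms to the identity. Each of them is a covering of degree one, so $F^{(n)}$ is a diffeomorphism isotopic to the identity. On $U$ we have
$$
(F^{(n)})^*\vp'=(F_{\sigma(z)}^*\phi)(nx)+O(1/n).
$$
Hence, for large $n$, the forms $\vp^{(n)}(T/n^2)$ and $(F^{(n)})^*\vp'$ differ by less than $2/k$ in the metric of the latter. In choice (3) we take $n_k$ so large that this holds and $s_k:=T/n_k^2<1/k$, and we let $h_k$ be the inverse of $F^{(n_k)}$. Since $\|\vp'-\vp\|_{C^0}<1/k$, part (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
For $\eta>0$, we say that a solution $\chi(t)$ has an {\it $\eta$-epoch} on the interval $I=[t_*-\lambda^{-2}/\eta,\ t_*+\lambda^{-2}/\eta]$ if $\lambda>1/\eta$ and:
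\begin{enumerate}[{\small$\bullet$}]
\item $\vol(M,\chi(t_*))<\eta$ and $\fca(\chi(t_*))>3-\eta$.
\item There is a compact set $E$, of relative volume greater than $1-\eta$ at time $t_*$, each point of which is the centre of an embedding $F$ of the closed Euclidean ball of radius $1/\eta$ such that
$$
F^*\big(\lambda^3\chi(t_*+\lambda^{-2}t)\big)-\phi_J(t),\qquad |t|\leq1/\eta,
$$
has $C^{\lfloor1/\eta\rfloor}$-norm less than $\eta$.
\end{enumerate}
This condition is invariant under diffeomorphisms. Since $E$ is compact, it is also open in the $C^\infty$-topology on $M\times I$.

The solutions $\vp_k(t)$ of Proposition \ref{homogenize} have an $\eta$-epoch inside $(0,s_k)$ for all large $k$. Indeed, take $\lambda=n_k$ and $t_*=2n_k^{-2}/\eta$, and apply part (ii) with $T=3/\eta$. The solution $\phi_J(2/\eta+t)$ is a pull-back of $\phi_J(t)$ by a fixed linear map. By \eqref{evol}, the volume forms change by a uniformly bounded factor up to time $t_*$. So at that time the total volume still tends to $0$, the relative volume of the set in Theorem \ref{main} (ii) still tends to $1$, and $\fca\to3$ as in the proof of Corollary \ref{sup}.

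We construct solutions $\vp^j(t)$ on intervals $[r_j,T]$, beginning with $\vp^0=\vp$ and $r_0=0$. Given $\vp^j$ and a number $\delta_j>0$, apply Proposition \ref{homogenize} to the structure $\vp^j(r_j)$, and then Lemma \ref{C0} to the solution $\vp^j$ and the sequence $\chi_k=h_k^*\vp_k(s_k)$. For large $k$, after a pull-back and a translation in time, $\vp_k(t)$ becomes a solution $\vp^{j+1}$ on $[r_{j+1},T]$, with $r_{j+1}=r_j-s_k$, such that:
\begin{enumerate}[{\small$\bullet$}]
\item $0<r_j-r_{j+1}<\delta_j$, and $\vp^{j+1}$ lies in the class $[\vp(0)]$.
\item $\|\vp^{j+1}-\vp^j\|_{C^{m+j}}<\delta_j$ on $M\times[r_j+\delta_j,T]$.
\item $\vp^{j+1}$ has a $\frac1{j+1}$-epoch on an interval inside $(r_{j+1},r_j)$.
\end{enumerate}
Each $\delta_j$ may be chosen after $\vp^j$. We take these numbers decreasing, with $\sum\delta_j<\ep$, and so small that $[r_j+\delta_j,T]$ contains all the epochs constructed so far. We also take them so small that the sum of all later corrections preserves these epochs, and preserves positivity on $M\times[r_j+\delta_j,T]$.

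Then $r_j$ decreases to some $t_-\in(-\ep,0)$, and $\vp^j$ converges smoothly on compact subsets of $M\times(t_-,T]$ to a Laplacian flow $\tilde\vp$ in the class $[\vp(0)]$. It satisfies (i). It has a $\frac1j$-epoch inside $(r_j,r_{j-1})$ for every $j\geq1$, which gives (iii). Finally, (ii) holds because the volume is non-decreasing in $t$ and is less than $1/j$ at the centre of the $j$-th epoch.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holonomy}]
Apply Theorem \ref{flow} to the constant solution $\bar\vp$ on $[0,1]$, with $m$ large and $\ep$ small. Then $\tilde\vp(1)$ lies in the neighbourhood given by (c).
\end{proof}

\begin{remark}
Since $\lambda_j^2(t_j-t_-)\to\infty$, the quantity $(t-t_-)\sup_M|\scal|$ is unbounded as $t\to t_-$. Along a compact Ricci flow on $(t_-,T]$ in dimension seven, the maximum principle gives $\scal\geq-\frac{7}{2(t-t_-)}$. Theorem \ref{flow} shows that no estimate of this form holds for the Laplacian flow on any compact manifold, in any cohomology class containing a closed $G_2$-structure.
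\end{remark}

\end{document}
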